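\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}_p}
\newcommand{\Zbar}{\bar{\mathbb{Z}}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ord}{\mathrm{ord}_p}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

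\title[Reductions of crystalline representations and Fuchsian systems]{Determination of generic mod $p$ reductions of crystalline representations using Fuchsian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/\Q_p$ be a finite extension with ramification index $e$, and let $\bar\rho$ be a semisimple, $m$-generic mod $p$ representation of $G_K$ of dimension $d$. We classify the crystalline representations with reduction $\bar\rho$ and Hodge--Tate weights in $[0,h]$, provided $m\geq c(d)\,e\log_p(ph)$. The weights may therefore be exponentially large in $p$, and there is no condition on the slopes or on the Hodge filtration. These representations correspond bijectively to cycles of Fuchsian differential systems on $\mathbb{P}^1$ with Laurent polynomial solutions, and the exponents of the systems give the tame inertia weights of $\bar\rho$. Under a non-resonance condition, such a cycle determines the reduction in all weights. For $d=2$ and $K$ unramified we solve the systems and list the lifts in closed form.
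\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $K/\Q_p$ be a finite extension with ramification index $e$, residue degree $f$ and absolute Galois group $G_K$. A weakly admissible filtered $\varphi$-module $D$ over $K$, with coefficients in $\Qbar$, determines a crystalline representation $V=V(D)$ with $D_{cris}(V^*)\cong D$. The Hodge--Tate weights of $V$ are the jumps of the filtration. We write $\bar V$ for the semisimplified reduction of a stable lattice. Fontaine and Laffaille \cite{FL} showed how to read $\bar V$ from $D$ when $e=1$ and the weights lie in $[0,p-2]$.

For much larger weights, most of the known results concern the two-dimensional representations $V_{k,a_p}$ of $G_{\Q_p}$. Our starting point is the article \cite{GK} of Ganguli and Kumar. They compute $\bar V_{k,a_p}$ for several ranges of weights below $p^2$ and non-integral slopes, using Berger's local constancy theorem \cite{Be} and the mod $p$ local Langlands correspondence for $\GL_2(\Q_p)$. That correspondence is not available for other fields or in higher dimension.

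In this article we treat every dimension $d\geq2$, ramified as well as unramified fields, and all slopes, under a genericity condition on the reduction. The answer is given by linear differential equations on the projective line.

Fix a uniformizer $\pi$ of $K$, and normalize the valuation by $v(\pi)=1$. Let $W$ be the ring of Witt vectors of the residue field, and let $E\in W[u]$ be the minimal polynomial of $\pi$. Number the embeddings $\iota_n:W\to\Zbar$ by $n\in\Z/f\Z$, so that $\iota_{n+1}=\iota_n\circ\varphi$, and put $E_n=\iota_n(E)$. For $\delta\in\Z_{(p)}/\Z$ let $\chi_\delta$ be the tame character $g\mapsto g(\pi^\delta)/\pi^\delta$ of the inertia group $I_K$. We view it in $\bar{\mathbb F}_p^\times$ through a fixed extension of $\iota_0$. A semisimple representation $\bar\rho$ with $\bar\rho|_{I_K}\cong\bigoplus_i\chi_{\delta_i}$ is called \emph{$m$-generic} if $p^n(\delta_i-\delta_j)$ has distance at least $m/p$ from $\Z$ for all $i\neq j$ and $n\geq0$. Put $\partial=u\,\frac{d}{du}$.

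\begin{dfn}\label{datum}
A \emph{Fuchsian datum} $\cF$ of rank $d$ consists of three $d\times d$ matrices $\sigma_n$, $N_n$, $B_n(u)$ for each $n\in\Z/f\Z$. Here $\sigma_n$ is diagonal, with rational entries $\sigma_{n,i}$ that are distinct modulo $\Z$, and $N_n\in\GL_d(\Zbar)$ is a monomial matrix. We put $\sigma_n'=pN_n\sigma_{n+1}N_n^{-1}$, and we require that $\sigma'_n-\sigma_n$ have integer entries and that the following hold.
\begin{enumerate}
\item[(F1)] The $(i,j)$ entry of $E_nB_n$ is a $\Qbar$-linear combination of the $u^\nu$ with $0\leq\nu\leq e$ and $\nu\in\sigma_{n,i}-\sigma_{n,j}+\Z$. Moreover $B_n(0)=\sigma_n$ and $B_n(\infty)=\sigma_n'$.
\item[(F2)] The coefficients of $E_n\cdot(B_n-\sigma_n')$ have positive valuation.
\item[(F3)] The solutions $Y=(Y_i)$ of $\partial Y=B_nY$ with $Y_i\in u^{\sigma_{n,i}}\Qbar[u^{\pm1}]$ form a space $D_n$ of dimension $d$.
\end{enumerate}
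Two data are \emph{equivalent} if one is obtained from the other by conjugating $\sigma_n$ and $B_n$ by monomial matrices $g_n\in\GL_d(\Qbar)$ and replacing $N_n$ by $g_nN_ng_{n+1}^{-1}$.
\end{dfn}

Let $\ev_n^0(Y)$ be the vector whose $i$-th entry is the coefficient of $u^{\sigma_{n,i}}$ in $Y_i$. Define $\ev_n^\infty(Y)$ in the same way with $\sigma_n'$. Both maps are isomorphisms $D_n\to\Qbar^d$ (see \S\ref{direct}). We make $D(\cF)=\prod_nD_n$ into a filtered $\varphi$-module as follows.
\begin{itemize}
\item The Frobenius $D_{n+1}\to D_n$ is $(\ev_n^\infty)^{-1}\circ N_n\circ\ev_{n+1}^0$.
\item For an embedding $\kappa:K\to\Qbar$ above $\iota_n$, the subspace $\mathrm{Fil}^i_\kappa\subset D_n$ consists of the solutions that vanish to order at least $i$ at $u=\kappa(\pi)$.
\end{itemize}
Let $\bar\rho(\cF)$ be the semisimple representation of $G_K$ attached to the \'etale $\varphi$-module with matrices $u^{\sigma_n'-\sigma_n}\bar N_n$ (see \S\ref{types}). Its restriction to $I_K$ is $\bigoplus_i\chi_{\sigma_{0,i}}$.

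Put $C=(2d+3)(d-1)e+1$. We call $x\in\Q$ \emph{non-resonant} if
\begin{equation}\label{nonres}
p|x|\geq C\qquad\text{and}\qquad p|x-a|\geq C(1+\ord a)\quad\text{for all integers }a\neq0 .
\end{equation}
A datum is non-resonant if all the $\sigma_{n,i}-\sigma_{n,j}$ with $i\neq j$ are. Our first result has no bound on the weights.

\begin{theorem}\label{intro1}
If $\cF$ is a non-resonant Fuchsian datum, then $D(\cF)$ is weakly admissible, and $V=V(D(\cF))$ satisfies $\bar V\cong\bar\rho(\cF)$.
\end{theorem}

Our main result says that every lift arises in this way, exactly once, as long as the \emph{logarithm} of the weights is small compared with the genericity.

\begin{theorem}\label{intro2}
There is a constant $c(d)$, depending only on $d$, with the following property. Let $h\geq1$, and let $\bar\rho:G_K\to\GL_d(\bar{\mathbb F}_p)$ be semisimple and $m$-generic with
$$m\geq c(d)\,e\log_p(ph).$$
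Then every Fuchsian datum $\cF$ with $\bar\rho(\cF)\cong\bar\rho$ and filtration jumps in $[0,h]$ is non-resonant. The map $\cF\mapsto V(D(\cF))$ is a bijection from the equivalence classes of these data to the isomorphism classes of crystalline representations $V$ with Hodge--Tate weights in $[0,h]$ and $\bar V\cong\bar\rho$.
\end{theorem}

The number $m$ can be a fixed positive fraction of $p$, so the theorem reaches weights of size $p^{\epsilon p}$, with $\epsilon>0$ depending on $d$ and $e$. The description is algebraic. For given $\bar\rho$ and $h$ there are finitely many possible $\sigma$ (Lemma \ref{exponents}). For each of them, (F3) is a system of polynomial equations in the finitely many coefficients of $E_nB_n$.

We solve these equations when $d=2$ and $K$ is unramified. Take $\pi=-p$, and let the weights at $\iota_n$ be $\{0,h_n\}$ with $h_n\geq1$. In this case $C=8$. A \emph{pattern} consists of signs $\varepsilon_n$, integers $i_n,j_n$ with $i_n+j_n=h_n$, and positive non-integral rational numbers $x_n$ such that
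\begin{equation}\label{pattern}
\varepsilon_n\,p\,x_{n+1}=x_n+i_n-j_n,\qquad |x_n-px_{n+1}|\leq h_n\leq x_n+px_{n+1}.
\end{equation}
Omitting the index $n$ where possible, we put
$$a=\lfloor x_n\rfloor,\qquad r=\Big\lfloor\frac{x_n+h-px_{n+1}}2\Big\rfloor,\qquad R=a+h-r,$$
$$\Lambda=\binom Rr\binom ar^{-1},\qquad \Xi=(-1)^{a+r}p^a\binom ar\binom Ra^{-1}.$$
For each $n$ choose $\gamma\in\Qbar$ with $v(\gamma)>0$, and with $v(\gamma)<1+v(ij)$ if $ij\neq0$. Put $\alpha=p^r\gamma/((R-r)\Lambda)$. Choose also $N_n\in\GL_2(\Zbar)$, diagonal if $\varepsilon_n=1$ and antidiagonal if $\varepsilon_n=-1$. Give $D_n=\Qbar e_1\oplus\Qbar e_2$ the Hodge line $\mathrm{Fil}^{h_n}$ in the following table, and let the Frobenius $D_{n+1}\to D_n$ have matrix $\Psi_nN_n$.
\begin{equation}\label{table}
\begin{array}{c|c|c|c}
\text{case}&\text{condition}&\Psi&\text{Hodge line spanned by}\\ \hline
\text{I}&\varepsilon=1,\ i>0&\diag(p^i\Lambda,\ p^j\Lambda^{-1})&(h-r)e_1+\gamma\,\Xi\,e_2\\[2pt]
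\text{II}&\varepsilon=1,\ i=0&\diag(1,\ p^h)&\gamma\,e_1+ph\,\Xi\,e_2\\[2pt]
\text{III}&\varepsilon=-1,\ i<0&\left(\begin{smallmatrix}0&p^h/\alpha\\-\alpha&0\end{smallmatrix}\right)&(h-r)e_1+\gamma\,\Xi\,e_2\\[6pt]
\text{IV}&\varepsilon=-1,\ i=0&\left(\begin{smallmatrix}1&0\\-\alpha&p^h\end{smallmatrix}\right)&e_2
\end{array}
\end{equation}

\begin{theorem}\label{intro3}
Let $K$ be unramified.
\begin{enumerate}
\item If all the $x_n$ are non-resonant, then the filtered $\varphi$-module given by \eqref{table} is weakly admissible. Its reduction is attached to the \'etale $\varphi$-module with matrices $\diag(u^{i_n},u^{j_n})\bar N_n$, and is irreducible exactly when $\prod_n\varepsilon_n=-1$.
\item Let $V$ be crystalline of dimension two with weights $\{0,h_n\}$. If $\bar V$ is $m$-generic with $m\geq c(2)\log_p(p\max_nh_n)$, then $V$ is one of the representations in $(1)$.
\end{enumerate}
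\end{theorem}

When no triangle in \eqref{pattern} is degenerate, the answer can be stated in terms of slopes.

\begin{cor}\label{slopes}
Fix a pattern with $x_n$ non-resonant and $i_nj_n\neq0$ for all $n$, and put $z_n=v(\Xi_n/(h_n-r_n))$. Let $D$ have Frobenius matrices $\diag(p^{h_n}/\lambda_n,\lambda_n)$ and Hodge lines spanned by $e_1+e_2$. Suppose that
$$v(\lambda_n)=r_n-v(\Lambda_n)+\tfrac12(z_{n+1}-z_n)+\tfrac12(t_{n+1}-\varepsilon_nt_n)$$
for some rational numbers $0<t_n<1+v(i_nj_n)$. Then $D$ is weakly admissible, and its reduction is the one in Theorem \ref{intro3} $(1)$ for a suitable choice of the $N_n$. In particular its restriction to inertia depends only on the pattern.
\end{cor}

Our results have three limitations. Non-generic reductions are not treated. The prime must be large compared with $d$ and $e$: Theorem \ref{intro3} $(1)$ needs $p\geq17$, and we have not optimized $c(d)$. Finally, the bound on $h$ in Theorem \ref{intro2} cannot simply be dropped (Remark \ref{zigzag}).

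We now compare with earlier work, beginning with $K=\Q_p$ and $d=2$. The reduction $\bar V_{k,a_p}$ is known for $k\leq2p+1$ by Breuil \cite{Br}, and for large slopes by Berger--Li--Zhu \cite{BLZ} and Bergdall--Levin \cite{BL}. Slopes up to $2$ are the subject of a series of papers, including \cite{BuG}, \cite{BGR} and \cite{GM}. Bhattacharya--Ghate--Vangala \cite{BGV} treat fractional slopes less than $p-1$, and Rozensztajn \cite{Ro} gives an algorithm. Liu--Truong--Xiao--Zhao \cite{LTXZ} determine the slopes of the crystalline lifts of very generic reducible representations in all weights. In that case their result also covers the resonant lifts, which ours does not. Corollary \ref{Qp} spells out Theorem \ref{intro3} for $\Q_p$, and Remark \ref{compare} compares it with \cite{GK}, \cite{BGV} and \cite{BGR}.

Over unramified extensions, Dousmanis \cite{Do} and Guzman \cite{Gu} compute two-dimensional reductions for parameters of large valuation or for certain weights below $2p$. In higher dimension, Bhatt--Gee--Kisin \cite{BGK} constrain the possible reductions in terms of the Hodge--Tate weights. The closest work to ours is the theory of local models of Le--Le Hung--Levin--Morra \cite{LLHLM}; see also \cite{BLL}. We owe to it the idea of replacing Kisin's monodromy condition by an algebraic one. There the genericity is at least linear in $h$, so that $h<p$. As in \cite{BL}, we compute reductions by finding a good basis of Kisin's $\varphi$-module on the unit disc.

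\subsection{Outline of the proof}
Kisin attaches to $D$ a vector bundle on the open unit disc with a Frobenius and a connection. The singular points of the connection lie on the circles $v(u)=1,1/p,1/p^2,\dots$. The annulus $1/2\leq v(u)\leq p/2$ is a fundamental domain for $u\mapsto u^p$, and it contains only the first of these circles. A Fuchsian datum is an algebraic model of the connection on such an annulus. The matrices $N_n$ glue one end of the annulus to the other.

We rescale bases by fractional powers of $u$ dictated by $\bar\rho$. Every non-constant term of a transition matrix then has an exponent of size at least $m/p$. The annulus has width comparable to $p$, so the valuation of such a term changes across it by an amount comparable to $m$. This gain pays for all denominators, as soon as they are known to be logarithmic in the weights. The logarithmic bounds come from a theorem of Dwork and Robba.

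In \S\ref{binom} we solve the systems of rank two. In \S\ref{direct} we correct a Fuchsian datum to an \'etale basis by a contraction, which proves Theorem \ref{intro1}. In \S\ref{logbound} we start from a Galois lattice and construct a basis on the fundamental annulus with logarithmic bounds. In \S\ref{elim} a second contraction makes the connection in this basis exactly Fuchsian. Uniqueness is proved in \S\ref{main}.

\section{Background}

\subsection{Types and Laurent series}\label{types}
We work over a finite extension $L/\Q_p$ containing the images of $K$, with ring of integers $\cO$ and uniformizer $\varpi$. We enlarge $L$ when needed. All series $X=\sum_\nu X[\nu]u^\nu$ have exponents in $\frac1k\Z$ for some $k$ prime to $p$. For real $s$ put
$$v_s(X)=\inf_\nu\,(v(X[\nu])+s\nu).$$
For matrices and for tuples of matrices we take the minimum over all entries. The series \emph{converges at $s$} if $v(X[\nu])+s\nu\to\infty$ as $|\nu|\to\infty$. On convergent scalar series $v_s$ is a valuation, and we extend it to their quotients. It is continuous in $s$ on an interval of convergence.

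A \emph{type} is a tuple $(\delta_n,N_n)$ of rational diagonal matrices $\delta_n$ and monomial matrices $N_n\in\GL_d(\cO)$ such that $\delta_n'=pN_n\delta_{n+1}N_n^{-1}$ is congruent to $\delta_n$ modulo $\Z$. The entries of $\delta_n$ then lie in $\Z_{(p)}$.

Let $K_\infty=K(\pi^{1/p^\infty})$. Fontaine's contravariant functor attaches a representation of $G_{K_\infty}$ to the \'etale $\varphi$-module with matrices $u^{\delta_n'-\delta_n}\bar N_n$. This representation is tame, with inertial characters $\chi_{\delta_{0,i}}$, because the matrices become constant after rescaling the basis by $u^{-\delta_n}$. The groups $G_{K_\infty}$ and $G_K$ have the same tame quotient, so we obtain a representation $\bar\rho(\delta,N)$ of $G_K$. It is semisimple when the inertial characters are distinct. Every semisimple $\bar\rho$ has this form, being a sum of representations induced from characters of unramified extensions. We call the type $m$-generic if $\bar\rho(\delta,N)$ is.

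Fix a type. Let $\cA$ be the set of tuples $X=(X_n)$ of matrix series such that $u^{-\delta_n}X_nu^{\delta_n}$ has integer exponents. Those that converge on an interval $I$ form an algebra $\cA_I$. Write $X=X^-+X^\circ+X^+$ for the decomposition into negative, zero and positive exponents. If the type is $m$-generic with $m>0$, then $X^\circ$ is diagonal, and all non-zero exponents have absolute value at least $m/p$. Hence for $s\leq s'$
\begin{equation}\label{gap}
v_{s'}(X^+)\geq v_s(X)+(s'-s)\frac mp,\qquad v_s(X^-)\geq v_{s'}(X)+(s'-s)\frac mp .
\end{equation}

\subsection{Kisin modules and frames}\label{frames}
Let $D=\prod D_n$ be a filtered $\varphi$-module with non-negative jumps. Choose bases $\underline d_n$, and let $\Phi_n$ be the matrix of $\varphi:D_{n+1}\to D_n$. Let $\cS$ be the set of tuples $M=(M_n)$ such that $u^{-\delta_n}M_n$ has integer exponents. For $X\in\cA$ and $M\in\cS$ put
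$$\varphi(X)_n=N_nX_{n+1}(u^p)N_n^{-1},\qquad\varphi(M)_n=N_nM_{n+1}(u^p)\Phi_n^{-1}.$$
Then $\varphi(XM)=\varphi(X)\varphi(M)$ and $v_s(\varphi X)=v_{ps}(X)$. In both cases the image of $\varphi$ is defined by requiring the exponents of each entry to lie in a certain class modulo $p\Z$. Let $\psi$ be the operator that deletes all other monomials and then applies $\varphi^{-1}$. For $X\in\cA$ and $Y$ in $\cA$ or $\cS$ we have
$$\psi(X\varphi(Y))=\psi(X)Y,\qquad v_{ps}(\psi X)\geq v_s(X).$$

Kisin \cite[\S1.2]{Ki} constructs a vector bundle $\cM=\prod\cM_n$ on the open unit disc, consisting of meromorphic $D$-valued functions. The Frobenius identifies $\varphi^*\cM_{n+1}$ with $\cM_n$ away from the roots of $E_n$. On the disc $v(u)>1/p$, the bundle $\cM_n$ is generated by $D_n$ away from these roots, and by $\sum_i(u-\kappa(\pi))^{-i}\mathrm{Fil}^i_\kappa$ near $\kappa(\pi)$.

We call $M\in\cS$ a \emph{frame} on an interval $I\subset(0,\infty)$ if it converges on $I$ and $\underline d_nM_n^{-1}u^{\delta_n}$ is a basis of $\cM_n$ on the annulus $v(u)\in I$. The description of $\cM$ gives the following.
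\begin{enumerate}
\item[(a)] If $M$ is a frame on $I$, then the frames on $I$ are the $XM$ with $X\in\cA_I^\times$.
\item[(b)] If $1\notin I$ and $M$ is a frame on $pI$, then $\varphi(M)$ is a frame on $I$.
\item[(c)] Let $I\subset(1/p,\infty)$. Then $M$ is a frame on $I$ if and only if $M_n$ is invertible away from the roots of $E_n$, and near each root has the form $U\cdot(u-\kappa(\pi))^\mu\,\Upsilon$. Here $U$ is holomorphic and invertible, $\Upsilon$ is constant, and $\underline d_n\Upsilon^{-1}$ is a basis adapted to $\mathrm{Fil}_\kappa$ with jumps $\mu$.
\item[(d)] If $M=A\varphi(M)$, then the Frobenius of $\cM$ in the corresponding basis has matrices $u^{-\delta_n}A_nu^{\delta_n'}N_n$.
\end{enumerate}

\subsection{Some crucial results}
We use three results from the literature.

\begin{theorem}[{\cite[Theorem 1.3.8, Proposition 2.1.5, Lemma 2.1.15]{Ki}, \cite[Theorem 6.3.3]{Ke}}]\label{kisin}
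Let $D$ have jumps in $[0,h]$.
\begin{enumerate}
\item Suppose that $\cM$ has a basis on an annulus $0<v(u)\leq s$ in which the Frobenius matrices and their inverses have coefficients in $\cO$. Then $D$ is weakly admissible. The reductions of these matrices define the \'etale $\varphi$-module of $T/\varpi T$, for a $G_{K_\infty}$-stable lattice $T\subset V(D)$.
\item Suppose that $D$ is weakly admissible, and let $T\subset V(D)$ be a $G_K$-stable lattice. Then $\cM$ has a basis on the open disc whose Frobenius matrices $A_n$ satisfy $A_n,\,E_n^hA_n^{-1}\in\mathrm{M}_d(\cO[[u]])$. Their reductions define the \'etale $\varphi$-module of $T/\varpi T$.
\end{enumerate}
\end{theorem}

The basis in (2) spans the Kisin module $\mathfrak M$ of $T$. Embed $W[[u]]$ in $A_{inf}$ by $u\mapsto[\pi^\flat]$.

\begin{theorem}[{Liu \cite[Theorem 2.3.1 and \S3]{Liu}}]\label{liu}
In the situation of Theorem \ref{kisin} $(2)$, let $G_K$ act on $B^+_{cris}\otimes_WD$ through the first factor. Then the submodule $A_{inf}\otimes_{\varphi,W[[u]]}\mathfrak M$ is $G_K$-stable.
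\end{theorem}

\begin{theorem}[{Dwork--Robba \cite{DR}, \cite[Chapter IV, \S3]{DGS}}]\label{dr}
Let $\Omega$ be a complete valued extension of $L$. Let $U=1+\sum_{k\geq1}U_kx^k\in\mathrm{M}_d(\Omega[[x]])$ be such that $U$ and $U^{-1}$ converge on the open unit disc. If the coefficients of $\frac{dU}{dx}U^{-1}$ have valuation at least $-b$, with $b\geq0$, then
$$v(U_k)\geq-(d-1)\big(b+e\lfloor\log_pk\rfloor\big).$$
\end{theorem}

We apply this theorem at a generic point of a circle.

\begin{lemma}\label{project}
Assume $p\geq d$. Let $M$ be a $d\times d$ matrix series converging at $s$, with $\det M\neq0$ and $v_s(\partial M\cdot M^{-1})\geq-b$, where $b\geq0$. Let $M'$ be the sum of the terms of $M$ whose exponents lie in a given class modulo $p^t\Z_p$. Then
$$v_s(M'M^{-1})\geq-(d-1)(b+et).$$
\end{lemma}

\begin{proof}
Let $\Omega$ be the completion for $v_s$ of the field of quotients of convergent series. For a non-zero scalar series $g$ we have $g(u(1+x))=\sum_k\binom\partial kg\cdot x^k$. The exponents of $g$ lie in $\Z_p$, so $g(u(1+x))/g(u)$ is a unit of $\cO_\Omega[[x]]$. It follows that $U(x)=M(u(1+x))M(u)^{-1}$ satisfies the hypotheses of Theorem \ref{dr}, with $U_k=\binom\partial kM\cdot M^{-1}$.

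Let $\sum_ka_k\binom\nu k$ be the Mahler expansion of the characteristic function of the given class. Then $M'M^{-1}=\sum_ka_kU_k$. On functions of period $p^t$, the $p^t$-th power of the difference operator is divisible by $p$. Hence $v(a_k)\geq e\lfloor k/p^t\rfloor$. If $\lfloor\log_pk\rfloor=t+j$ with $j\geq1$, this is at least $ep^j\geq e(d-1)j$. So every term $a_kU_k$ satisfies the required bound.
\end{proof}

The next lemma is a case of Levelt's normal form.

\begin{lemma}\label{levelt}
Suppose that a system $dY/dx=B(x)Y$ has at most a simple pole at $x=0$ and that all its solutions are holomorphic there. Then a basis of solutions adapted to the filtration by order of vanishing has matrix $U(x)x^\mu$, with $U(0)$ invertible. The orders $\mu_i$ are the eigenvalues of the residue.
\end{lemma}

\begin{proof}
The leading coefficient of a solution of order $\mu_i$ is an eigenvector of the residue with eigenvalue $\mu_i$. The leading coefficients of basis elements of the same order are independent, since the basis is adapted. So all the leading coefficients are independent.
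\end{proof}

\subsection{Notations and conventions}\label{conv}
\begin{enumerate}
\item We assume $d\geq2$. An $m$-generic type then has $p\geq dm$.
\item An identity between tuples is meant for every $n$, and we usually omit the index.
\item In \S\S\ref{logbound}--\ref{main} we put $\ell=e\log_p(ph)$ and assume $m\geq c(d)\ell$. Constants implied by $O(\cdot)$ depend only on $d$, and $c(d)$ is chosen large in terms of them. In particular $p\geq20$ and $p\geq e$.
\item In those sections a matrix $X$ is called \emph{bounded} on $I$ if $v_s(X)\geq-O(\ell)$ for all $s\in I$.
\end{enumerate}

\section{Binomial identities}\label{binom}

In this section $d=2$, $e=1$ and $\pi=-p$.

\begin{lemma}\label{identities}
Let $0\leq r\leq a<R$ be integers. Put $h=R+r-a$ and $\Lambda=\binom Rr\binom ar^{-1}$. For $k$ in $J=\{0,\dots,r\}\cup\{a+1,\dots,R\}$ put $c_k=\prod_{k'\in J\setminus\{k\}}(k-k')^{-1}$. Let
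$$F^{lo}=\sum_{k=0}^rc_ky^k,\qquad F^{hi}=\sum_{k=a+1}^Rc_ky^k.$$
The coefficient sequence of each of these polynomials satisfies
\begin{equation}\label{rec}
(k+1)(k-a)c_{k+1}=(k-r)(k-R)c_k\qquad(k\in\Z),
\end{equation}
and $F^{lo}+F^{hi}$ vanishes to order $h$ at $y=1$. With $c^*=-(a+1)c_{a+1}$ we have
$$\frac{c_r}{c_0}=(-1)^r\Lambda,\qquad\frac{(R-r)c_R}{c^*}=\frac{(-1)^{h-r}}\Lambda,\qquad\frac{c_0}{c^*}=\frac{(-1)^r}{h-r}\binom ar\binom Ra^{-1}.$$
\end{lemma}

\begin{proof}
Inside each of the two intervals the quotient $c_{k+1}/c_k$ telescopes, which gives \eqref{rec}. At the ends of the intervals both sides vanish. The set $J$ has $h+1$ elements, so Lagrange interpolation shows that $\sum_{k\in J}c_kk^t$ is $0$ for $t<h$ and $1$ for $t=h$. This gives the order of vanishing. The three quotients follow from
$$c_0^{-1}=(-1)^h\frac{r!\,R!}{a!},\qquad c_r^{-1}=(-1)^{h-r}\frac{r!\,(R-r)!}{(a-r)!},$$
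\[c_{a+1}^{-1}=(-1)^{h-r-1}\frac{(h-r-1)!\,(a+1)!}{(a-r)!},\qquad c_R^{-1}=\frac{(h-r-1)!\,R!}{(R-r-1)!}.\qedhere\]
\end{proof}

\begin{prop}\label{ranktwo}
The modules $D(\cF)$, for Fuchsian data of rank two with jumps $\{0,h_n\}$, are exactly those given by \eqref{table}. Under this correspondence $\sigma_{n,1}-\sigma_{n,2}=x_n$ and $\sigma_n'-\sigma_n=\diag(i_n,j_n)$.
\end{prop}

\begin{proof}
After an equivalence we may assume that $x_n=\sigma_{n,1}-\sigma_{n,2}>0$ for all $n$. Fix $n$. Write $x_n=a+\epsilon$ with $a\in\Z$ and $0<\epsilon<1$, and write $\sigma'-\sigma=\diag(i,j)$. By (F1) and (F2),
$$(u+p)B=u\sigma'+p\sigma+\begin{pmatrix}0&\beta u^\epsilon\\\gamma u^{1-\epsilon}&0\end{pmatrix},\qquad v(\beta)>0,\quad v(\gamma)>0.$$
The residue at $u=-p$ has eigenvalues $0$ and $h$ if and only if $i+j=h$ and $\beta\gamma=-pij$. If $ij\neq0$, the conditions on $\beta$ and $\gamma$ therefore say that $0<v(\gamma)<1+v(ij)$.

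Put $y=-u/p$, and write a solution as $Y=u^{\sigma_2}(u^\epsilon F_1,F_2)$, with $F_1=\sum b_ky^k$ and $F_2=\sum c_ky^k$. The system becomes
\begin{equation}\label{firstorder}
\gamma b_k=(k-j)c_k-(k+1)c_{k+1},\qquad(k-a)b_k-(k-1-a-i)b_{k-1}=\frac\beta pc_k,
\end{equation}
and
$$\ev^0(Y)=\big((-p)^{-a}b_a,\ c_0\big),\qquad\ev^\infty(Y)=\big((-p)^{-a-i}b_{a+i},\ (-p)^{-j}c_j\big).$$
We use the basis $e_1,e_2$ of $D_n$ given by $\ev^0$. The Frobenius matrix is then $\Gamma^{-1}N$, where $\Gamma=\ev^\infty\circ(\ev^0)^{-1}$.

\medskip\noindent\textbf{Case (1).} $\gamma\neq0$.

Put $T_k=(k-j)(k-a-i)c_k-(k+1)(k-a)c_{k+1}$. Eliminating $b_k$ from \eqref{firstorder} gives $T_k=T_{k-1}$. For a Laurent polynomial this means $T_k=0$, which is \eqref{rec} with $\{r,R\}=\{j,a+i\}$ and $r\leq R$.

A non-zero Laurent polynomial solution of \eqref{rec} has order $0$ or $a+1$, and degree $r$ or $R$. If (F3) holds, then both orders and both degrees occur, so $r\geq0$ and $R>a$. For the solution of order $0$, the equations with $0\leq k\leq a$ force $r\leq a$. Conversely, if $0\leq r\leq a<R$, then Lemma \ref{identities} gives two independent solutions $Y^{lo}$ and $Y^{hi}$, and their sum spans the Hodge line.

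We have $\ev^0(Y^{hi})=\gamma^{-1}(-p)^{-a}c^*e_1$. If $i\neq0$ we also have $\ev^0(Y^{lo})=c_0e_2$, so the Hodge line is spanned by $(h-r)e_1+\gamma\Xi e_2$. Lemma \ref{identities} and \eqref{firstorder} now give $\Gamma$.
\begin{itemize}
\item If $j=r$, then $i>0$ and $\Gamma=\diag(p^{-i}\Lambda^{-1},p^{-j}\Lambda)$. This is case I.
\item If $j=R$ and $i<0$, then $\Gamma e_1=p^{-h}\alpha e_2$ and $\Gamma e_2=-\alpha^{-1}e_1$. This is case III.
\item If $j=R$ and $i=0$, then $\Gamma e_1=e_1+p^{-h}\alpha e_2$. The vector $e_2$ is the solution $F_1=0$, $F_2=(1-y)^h$. It spans the Hodge line, and $\Gamma e_2=p^{-h}e_2$. This is case IV.
\end{itemize}

\noindent\textbf{Case (2).} $\gamma=0$.

Now $ij=0$. One solution is $F_1=y^a(1-y)^i$, $F_2=0$. A second one is
$$F_2=(1-y)^j,\qquad F_1=\frac\beta p\,y^a(1-y)^i\int y^{-a-1}(1-y)^{j-i-1}dy .$$
If $j=0$, or if $i=0$ and $h>a$, the integrand has a non-zero residue at $0$. Then (F3) forces $\beta=0$, and we get case I or case IV with $\gamma=0$. If $i=0$ and $h\leq a$, then $\beta$ is arbitrary and $\Gamma=\diag(1,p^{-h})$. Here $e_2$ is the solution with $F_2=(1-y)^h$ and
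$$F_1=\frac\beta p\sum_{k=0}^{h-1}(-1)^k\binom{h-1}k\frac{y^k}{k-a},\qquad\text{so that}\qquad F_1(1)=\frac{(-1)^h\beta}{ph}\binom ah^{-1}.$$
Thus the Hodge line is spanned by $\pm\beta e_1+ph\,\Xi e_2$, where $r=h$ and $R=a$. This is case II, with $\pm\beta$ as the parameter.

\medskip
It remains to match the ranges. In cases I and II we have $0\leq j\leq\min(a,h)$. Then $\sigma_1'>\sigma_2'$, so $N_n$ is diagonal. In cases III and IV we have $-a\leq i\leq0$ and $j>a$. Then $\sigma_1'<\sigma_2'$, so $N_n$ is antidiagonal. Since $\sigma_1'-\sigma_2'=x_n+i-j$, these two ranges are exactly the inequalities \eqref{pattern} for $\varepsilon_n=1$ and for $\varepsilon_n=-1$. In both, $r=\lfloor(x_n+h-px_{n+1})/2\rfloor$. Conversely, a pattern and a choice of the $N_n$ determine $\sigma$ uniquely through $\sigma_n'-\sigma_n=\diag(i_n,j_n)$.
\end{proof}

\section{Determination of the reduction from a Fuchsian datum}\label{direct}

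Let $\cF$ be a Fuchsian datum. We use the type $(\sigma,N)$ and put $\theta=(d-1)e$.

The lowest term of a non-zero solution lies in a single row $i$, because the $\sigma_{n,i}$ are distinct modulo $\Z$. Since $B_n(0)=\sigma_n$, its exponent is $\sigma_{n,i}$. So $\ev^0$ is injective, and hence bijective. The same argument with highest terms applies to $\ev^\infty$. Let $P$ be the fundamental matrix with $\ev^0(P)=1$, and put $\Gamma=\ev^\infty(P)$. In this basis $\Phi=\Gamma^{-1}N$. The argument just given also shows that
$$P=G_0u^\sigma=G_\infty u^{\sigma'}\Gamma,$$
where $G_0,G_\infty\in\cA$ are finite sums, $G_0-1$ has only positive exponents, and $G_\infty-1$ has only negative exponents.

The determinant of $P_n$ has no zeros in $\mathbb G_m$ other than roots of $E_n$. Hence $H_0=G_0^{-1}$ converges for $s>1$, and $H_\infty=G_\infty^{-1}$ converges for $s<1$. In these ranges $v_s(\det G_0)=0$ and $v_s(\det G_\infty)=0$ respectively. By Lemma \ref{levelt} and \S\ref{frames} (c), the tuple $P$ is a frame for $D(\cF)$ on $(1/p,\infty)$.

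A monomial $u^\nu$ in the $(i,j)$ entry of $G_0$ has an \emph{index}, the integer $\nu+\sigma_j-\sigma_i$. Since $\ev^0(P)=1$, the monomials of $G_0-1$ have non-zero index. Let $G_0^{(t)}$ be the sum of the terms of $G_0$ whose index is divisible by $p^t$. We make the same definitions for $G_\infty$, using $\sigma'$.

\begin{lemma}\label{truncate}
Assume $p\geq d$. Then $v_s(G_0^{(t)}H_0)\geq-\theta(t+1)$ for $s>1$, and $v_s(G_\infty^{(t)}H_\infty)\geq-\theta(t+1)$ for $0<s<1$.
\end{lemma}

\begin{proof}
By (F1) and (F2) we have $v_s(B_n)\geq-v_s(E_n)\geq-e$ for $s\geq0$. The $i$-th row of $G_0^{(t)}u^\sigma$ consists of the terms in the $i$-th row of $P$ with exponent congruent to $\sigma_i$ modulo $p^t$. Apply Lemma \ref{project} to $P$, one row at a time. For the second claim use $P\Gamma^{-1}$.
\end{proof}

The following estimates do not involve the weights. They are in the spirit of the bounds of Christol and Dwork \cite{CD} at regular singular points.

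\begin{lemma}\label{ends}
Let $\cF$ be non-resonant, and put $s_0=1-\theta/C$. Then
\begin{enumerate}
\item $v_{ps_0}(H_0-1)\geq2d\theta+\frac12$;
\item $v_{s_0}(G_\infty)+v_{s_0}(H_\infty)\geq-2d\theta$;
\item $v_0(G_\infty-1)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The type is $C$-generic, so $p\geq dC\geq2C$. Therefore the second inequality in \eqref{nonres} also holds for $x=0$. This covers the diagonal entries in what follows.

(1) By \eqref{nonres}, every exponent of $G_0^{(t)}-1$ is at least $C(t+1)/p$. Let $\nu$ be an exponent of $H_0-1$, and take $t=\lfloor p\nu/C\rfloor$, which is at least $1$. Then $H_0$ and $G_0^{(t)}H_0$ have the same coefficient of $u^\nu$. Letting $s\to1$ in Lemma \ref{truncate} gives
$$v(H_0[\nu])+\nu\geq-\theta(t+1)\geq-2\theta p\nu/C.$$
Hence
$$v(H_0[\nu])+ps_0\nu\geq\frac{p\nu}C\Big(C-3\theta-\frac Cp\Big)\geq C-3\theta-\frac12=2d\theta+\frac12.$$

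(2) The entries of $\sigma_n'/p$ are those of $\sigma_{n+1}$. So by \eqref{nonres}, a monomial $u^{-\nu}$ of $G_\infty-1$ whose index is divisible by $p^t$, with $t\geq1$, has $\nu\geq Ct$. Taking $t=\lfloor\nu/C\rfloor+1$ and arguing as in (1), we get $v(H_\infty[-\nu])-\nu\geq-\theta(t+1)$. Therefore
\begin{equation}\label{Hinf}
v(H_\infty[-\nu])\geq s_0\nu-2\theta .
\end{equation}
Thus $v_{s_0}(H_\infty)\geq-2\theta$, and Cramer's rule gives $v_{s_0}(G_\infty)\geq-2(d-1)\theta$.

(3) We have $\partial G_\infty+G_\infty\sigma'-\sigma'G_\infty=(B-\sigma')G_\infty$. The left side multiplies each monomial of $G_\infty$ by its index. As noted in (2), the index of a monomial $u^{-\nu}$ with $0<\nu<C$ is prime to $p$. The expansion of $B-\sigma'$ at infinity has only negative exponents, and $v_0(B-\sigma')>0$ by (F2). By induction on $\nu$ we get $v(G_\infty[-\nu])>0$ for $0<\nu<C$. The same then holds for $H_\infty$. For $\nu\geq C$, \eqref{Hinf} gives $v(H_\infty[-\nu])\geq C-3\theta>0$. So $v_0(H_\infty-1)>0$, which proves the claim.
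\end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}]
Consider the complete ball of $Z\in\cA$ that have only positive exponents, converge at $s_0$, and satisfy $v_{s_0}(Z)\geq\frac12$. For such $Z$ put
$$Q(Z)=G_\infty\Big(\varphi\big(H_0(1+Z)^{-1}\big)-1\Big)H_\infty .$$
By \eqref{gap}, passing from $s_0$ to $ps_0$ raises the valuation of a series with positive exponents by at least $(1-\frac1p)(C-\theta)\geq2d\theta+\frac12$. With Lemma \ref{ends} (1) and (2) this gives
$$v_{s_0}(Q(Z))\geq\tfrac12,\qquad v_{s_0}(Q(Z)-Q(Z'))\geq v_{s_0}(Z-Z')+\tfrac12 .$$
So $Z\mapsto-((1+Z)Q(Z))^+$ is a contraction of the ball. Let $Z$ be its fixed point. Then $(1+Z)(1+Q(Z))-1$ has no positive exponents. It has positive valuation at $s_0$, hence at every $s\leq s_0$. By Lemma \ref{ends} (3), the tuple
$$A=(1+Z)(1+Q(Z))\,G_\infty$$
is invertible on $[0,s_0]$ and satisfies $v_0(A-1)>0$.

Put $M=(1+Z)P$. This is a frame on $[s_0,\infty)$. Since $N\Phi^{-1}=\Gamma$, we have $\varphi(M)=\varphi((1+Z)G_0)\,u^{\sigma'}\Gamma$. Hence $M=A\varphi(M)$ as series converging at $s_0$. By \S\ref{frames} (a) and (b), the right side is a frame on $[s_0/p,s_0]$, so $M$ is a frame on $[s_0/p,\infty)$. Repeating this, we see that $M$ is a frame on $(0,\infty)$.

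By \S\ref{frames} (d), the Frobenius matrices of the resulting basis on $(0,s_0]$ and their inverses are integral. They reduce to $u^{\sigma_n'-\sigma_n}\bar N_n$. Theorem \ref{kisin} (1) shows that $D(\cF)$ is weakly admissible, and that $\bar V$ and $\bar\rho(\cF)$ agree on $G_{K_\infty}$. Both are tame, so they agree on $G_K$.
\end{proof}

\section{A logarithmic bound for Kisin modules}\label{logbound}

From now on the conventions of \S\ref{conv} (3) and (4) are in force. In this section and the next, $V=V(D)$ is crystalline with weights in $[0,h]$, and $\bar V\cong\bar\rho(\delta,N)$ is $m$-generic. Choose a stable lattice $T$ with semisimple reduction. Such a lattice exists after enlarging $L$: take a basis in which the reduction is block triangular with irreducible blocks, and rescale the blocks by successive powers of $\varpi^{1/d}$.

For a matrix series $M$ converging at $s$, with $\det M\neq0$, we define the \emph{defect}
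$$\Delta(M,s)=-\inf_\nu\,v_s\big(M[\nu]u^\nu\,M^{-1}\big).$$
For tuples we take the maximum over $n$. The defect does not change when $M$ is multiplied on the right by a constant invertible matrix. Expanding the product $XM$ shows that, for $X$ converging at $s$,
\begin{equation}\label{defect}
\Delta(XM,s)\leq\Delta(M,s)-v_s(X)-v_s(X^{-1}),\qquad\Delta(\varphi M,s)=\Delta(M,ps).
\end{equation}

\begin{prop}\label{logdefect}
Put $\eta=peh$. Let $M$ be the frame, for the trivial type $(0,1)$, given by a basis of the Kisin module of $T$. Then $\Delta(M,s)\leq O(\ell)$ for $0<s\leq1/\eta$.
\end{prop}

\begin{proof}
Note that $e\log_p\eta\leq2\ell$. Choose the basis of $D$ so that $M(0)=1$. Then $M=A\varphi(M)$ with $A$ as in Theorem \ref{kisin} (2), and $\Phi=A(0)$.

\medskip\noindent\textbf{Step 1.} \emph{A crude bound.} We have $v(\Phi^{-1})\geq-eh$ and
$$M_n-1=(A_n-\Phi_n)\Phi_n^{-1}+A_n(M_{n+1}(u^p)-1)\Phi_n^{-1}.$$
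Iterating gives $v_s(M-1)\geq\inf_{j\geq0}(p^js-(j+1)eh)$. For $s\geq\eta^{-3}$, the terms with $p^j\geq\eta^8$ are non-negative. Also $v_s(\det M_n)\leq0$, since the constant term is $1$. Hence
\begin{equation}\label{crude}
v_s(M^{\pm1})\geq-O(\eta^2)\qquad\text{for }s\geq\eta^{-3}.
\end{equation}

\noindent\textbf{Step 2.} \emph{The matrix $\partial M\cdot M^{-1}$ is bounded on $[1/(p\eta),1/\eta]$.} By continuity we may take $s$ irrational. Let $\underline\epsilon$ be a compatible system of primitive $p$-power roots of unity. Put $w=[\pi^\flat]^p$ and $q=[\underline\epsilon]^p$. For every integer $a$, some element of $G_K$ sends $w$ to $q^aw$. The matrix $\varphi(M)$ expresses the basis of $D$ in a basis of $\varphi^*\mathfrak M$. So Theorem \ref{liu} gives
\begin{equation}\label{galois}
M(q^aw)=X_a\,M(w),\qquad X_a\in\GL_d(A_{inf}\otimes\cO).
\end{equation}
Both sides have entries in $B^+\otimes L$, where $B^+=\bigcap_j\varphi^j(B^+_{cris})$ is the completion of $A_{inf}[1/p]$ for its Gauss valuations. Take the Gauss valuation with $v(p)=e$ and $v(w)=s$. For each $n$, extend it to a complete field $\Omega$ containing $B^+$ and $L$ compatibly with $\iota_n$. On power series in $w$ it induces $v_s$, and $v(q-1)=sep/(p-1)$.

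Consider the finite differences
$$\Delta_k=\sum_{a=0}^k(-1)^{k-a}\binom kaX_a=\sum_{j\geq0}(q^j-1)^kM[j]w^j\,M(w)^{-1}.$$
The first expression gives $v(\Delta_k)\geq0$. The second, together with \eqref{crude}, gives $v(\Delta_k)\geq ks-O(\eta^2)$. Summing the logarithmic series, we get
$$\log(q)\,(\partial M\cdot M^{-1})(w)=\sum_{k\geq1}(-1)^{k-1}\frac{\Delta_k}k .$$
Since $s\geq\eta^{-2}$, the terms with $k$ beyond a bound of size $O(\eta^4)$ are integral. The other terms have valuation at least $-e\log_pk\geq-O(\ell)$. As $s$ is irrational, the terms of the series for $\log q$ have distinct valuations. So $v(\log q)\leq v(q-1)\leq1$, and the claim follows.

\medskip\noindent\textbf{Step 3.} Let $s\in[1/(p\eta),1/\eta]$. Applying \eqref{crude} at $s/2$ and at $s$ gives
$$v_s(M[j]u^jM^{-1})\geq js/2-O(\eta^2).$$
So there is a $t$ with $et\leq O(\ell)$ such that these terms are integral for $j\geq p^t$. Each class modulo $p^t$ contains exactly one $j$ with $0\leq j<p^t$. Lemma \ref{project} and Step 2 therefore give $\Delta(M,s)\leq O(\ell)$.

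For smaller $s$ we use $v_s(A)\geq0$ and $v_s(A^{-1})\geq-ehs$. By \eqref{defect} we get $\Delta(M,s)\leq\Delta(M,ps)+ehs$. The errors in the iteration form a geometric series with sum at most $1$.
\end{proof}

We now carry this bound from the edge of the disc to the fundamental annulus. The operator $\psi^k$ plays the role of Tate's normalized traces, as in \cite{CC}.

\begin{prop}\label{goodframe}
After changing the basis of $D$, and changing $N$ without changing $\bar N$, there is a frame $M$ of type $(\delta,N)$ on $(0,0.9p]$ with the following properties.
\begin{enumerate}
\item On $(0,0.9]$ we have $M=A\varphi(M)$, with $A$ and $A^{-1}$ bounded. Both $A-1$ and $A^{-1}-1$ have only negative exponents, and $v_0(A-1)>0$.
\item We have $M=Su^\sigma$, where $\sigma$ is diagonal, $\sigma\equiv\delta$ modulo $\Z$, and $v_{p/2}(S-1)\geq0.4m-O(\ell)$.
\end{enumerate}
\end{prop}

\begin{proof}
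We write $X\equiv1$ if $X-1$ has coefficients in $\varpi\cO$. If such an $X$ converges at some positive $s$, then $v_s(X-1)>0$ for all small $s$.

\medskip\noindent\textbf{Step 1.} The \'etale $\varphi$-module of $T/\varpi T$ has a basis with matrices $u^{\delta_n'-\delta_n}\bar N_n$. Lift the change of basis to $g_n\in\GL_d(\cO[[u]][1/u])$, and multiply the frame of Proposition \ref{logdefect} on the left by $u^{\delta_n}g_n$. We obtain a frame $M$ of type $(\delta,N)$ on $(0,\infty)$, with $M=A\varphi(M)$ and $A\equiv1$. The exponents of $A$ are bounded below. Since $\det A_n\equiv1$ has no zeros on $0<v(u)<1$, we have $v_s(\det A_n)=0$ for $0<s<1$. By \eqref{defect} there is an $s_1>0$, which may depend on $T$, such that on $(0,s_1]$
$$\Delta(M,s)\leq O(\ell)\qquad\text{and}\qquad v_s(A-1)>0.$$

\noindent\textbf{Step 2.} Choose $k$ with $p^{1-k}\leq s_1$. Put $A^{(k)}=A\,\varphi(A)\cdots\varphi^{k-1}(A)$ and $X=\psi^k(A^{(k)})$. Then $X\equiv1$, the exponents of $X$ are bounded below, and $\psi^k(M)=XM$. Put
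$$Y=\varphi^k\psi^k(M)\cdot M^{-1}=\varphi^k(X)\,(A^{(k)})^{-1}.$$
This converges on $(0,p^{1-k})$. Each coefficient $M_n[\nu]$ has at most one non-zero row, so $\varphi^k\psi^k(M)$ is a sum of some of the terms $M[\nu]u^\nu$. Therefore $Y$ is bounded on $(0,p^{1-k})$.

On this interval $\det A^{(k)}$ has valuation $0$. It follows that $\det X_n$ is bounded on $(0,p)$. This series has integer exponents, so its coefficient of $u^{-j}$ has valuation at least $pj-O(\ell)$. Since $\det X_n\equiv1$ and $p$ is large compared with $\ell$, we get $v_s(\det X_n-1)>0$ for $0\leq s\leq0.9p$.

Thus $X$ is invertible on $(0,0.9p]$, with $X^{-1}\equiv1$. By Cramer's rule $Y^{-1}$ is bounded on $(0,0.9p^{1-k}]$. Consider the frame $M'=XM$, and $A'=XA\varphi(X)^{-1}\equiv1$. We have
$$\varphi^k(M')=YM,\qquad\varphi^k(A')=YA\,\varphi(Y)^{-1}.$$
So $\Delta(M',s)\leq O(\ell)$ on $(0,0.9p]$, and $A'^{\pm1}$ is bounded on $(0,0.9]$. We replace $(M,A)$ by $(M',A')$.

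\medskip\noindent\textbf{Step 3.} We look for $Z\in\cA$, with positive exponents and coefficients in $\varpi\cO$, such that
$$\big((1+Z)A(1+\varphi Z)^{-1}\big)^+=0.$$
Adding $\varpi^jZ'$ to $Z$ changes the left side by $\varpi^j(1-\varphi)Z'$ modulo $\varpi^{j+1}$. On integral series with positive exponents, $1-\varphi$ has the inverse $\sum_{i\geq0}\varphi^i$. So $Z$ exists by successive approximation. We have $v_s(Z)>0$ for all $s\geq0$, so replacing $M$ by $(1+Z)M$ preserves the bounds of Step 2.

Now $A^+=0$. The constant term $A^\circ$ is diagonal and congruent to $1$. Replace $N$ by $A^\circ N$, and $A$ by $A(A^\circ)^{-1}$. Then $A-1$ has only negative exponents, and the geometric series shows the same for $A^{-1}-1$. This proves (1).

\medskip\noindent\textbf{Step 4.} Fix $n$. The matrix $M$ is invertible on $[2,0.9p]$. So the series $Q_\nu=M[\nu]u^\nu M^{-1}$ converge there, and they are bounded by Step 2. By \eqref{gap},
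$$v_{p/2}(Q_\nu-Q_\nu^\circ)\geq0.4m-O(\ell).$$
If $\nu\in\delta_i+\Z$, then $Q_\nu$ is supported in row $i$. Hence $Q_\nu^\circ$ has a single entry $q_\nu$, in position $(i,i)$. From $\sum_\nu Q_\nu=1$ we get $\sum_{\nu\in\delta_i+\Z}q_\nu=1$. Choose $\sigma_i\in\delta_i+\Z$ with $v(q_{\sigma_i})\leq0$, and put $\Upsilon=\sum_iq_{\sigma_i}^{-1}M[\sigma_i]$. Then
$$v_{p/2}(u^\sigma\Upsilon M^{-1}-1)\geq0.4m-O(\ell).$$
In particular $\Upsilon$ is invertible. Changing the basis of $D_n$ by $\Upsilon^{-1}$ gives (2).
\end{proof}

\section{Elimination of the non-Fuchsian terms}\label{elim}

\begin{prop}\label{surj}
There is a Fuchsian datum $\cF$ with $D(\cF)\cong D$ and $\bar\rho(\cF)\cong\bar V$.
\end{prop}

\begin{proof}
Let $M=Su^\sigma$ and $A$ be as in Proposition \ref{goodframe}, and put $\sigma_n'=pN_n\sigma_{n+1}N_n^{-1}$. Fix $\lambda=O(\ell)$, with $\lambda\geq1$, such that
$$v_s(A)+v_s(A^{-1})\geq-\lambda\ \text{ for }s\leq0.9,\qquad v_{p/2}(S-1)\geq0.4m-\lambda.$$
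We may assume $m\geq100\lambda$.

Let $\pr$ be the projection of $\cA$ that keeps, in the $(i,j)$ entry, only the monomial $u^{\sigma_i-\sigma_j}$. Its image consists of the tuples $u^\sigma\Upsilon u^{-\sigma}$ with $\Upsilon$ constant. Let $\mathcal B$ be the ball of $\zeta$ in this image with $\zeta^\circ=0$ and $v_{p/2}(\zeta)\geq m/4$. For $\zeta\in\mathcal B$ put $\Sigma=S(1+\zeta)-1$. Replacing $S$ by $1+\Sigma$ amounts to a change of basis of $D$.

\medskip\noindent\textbf{Step 1.} For $Z\in\cA_{[1/2,p/2]}$ put $\|Z\|=\min(v_{1/2}(Z),v_{p/2}(Z))$. Then $v_s(Z)\geq\|Z\|$ on the whole interval. Put $Q=A\varphi(\Sigma)A^{-1}$, so that $v_{1/2}(Q)\geq m/4-\lambda$. Consider the equation
$$Z=-\big((1+Z)\Sigma\big)^--\big((1+Z)Q\big)^+ .$$
The first product is taken at $s=p/2$ and the second at $s=1/2$. The right side is an affine map of $Z$ whose linear part raises $\|\cdot\|$ by at least $m/4-\lambda$. So there is a unique solution $Z=Z(\zeta)$. It satisfies
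\begin{equation}\label{Zbounds}
\|Z(\zeta)\|\geq m/4-\lambda,\qquad\|Z(\zeta)-Z(\zeta')\|\geq v_{p/2}(\zeta-\zeta')-\lambda .
\end{equation}
Put
$$G_0=(1+Z)(1+\Sigma),\qquad G_\infty=(1+Z)A\,\varphi(1+\Sigma)=(1+Z)(1+Q)A .$$
By the equation for $Z$, the series $G_0$ has no negative exponents, and it is invertible for $s\geq p/2$. Likewise $G_\infty$ has no positive exponents, it is invertible for $s\leq1/2$, and $v_0(G_\infty-1)>0$.

\medskip\noindent\textbf{Step 2.} We choose $\zeta$ so that $\pr(G_0)$ and $\pr(\psi G_\infty)$ are constant. This means that
$$F(\zeta)=\pr(G_0)^++\pr(\psi G_\infty)^-$$
should vanish. Put $U=\psi((1+Z)A)-1=(\psi A-1)+\psi(ZA)$. Then $\psi G_\infty=(1+U)(1+\Sigma)$. With $\Sigma_1=\Sigma-\zeta=(S-1)(1+\zeta)$ we find
\begin{equation}\label{Fzeta}
F(\zeta)-\zeta=\pr\big(Z^++U^-+(Z\Sigma)^++(U\Sigma)^-+\Sigma_1^++\Sigma_1^-\big).
\end{equation}
We estimate each term at $s=p/2$. By \eqref{gap}, every $X\in\cA_{[1/2,p/2]}$ satisfies
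$$v_{p/2}(X^+)\geq\|X\|+0.4m,\qquad v_{p/2}(\psi(XA)^-)\geq v_{0.9}(XA)+0.4m\geq\|X\|-\lambda+0.4m .$$
We also have $v_{p/2}(\psi(XA))\geq\|X\|-\lambda$. The series $\psi A-1$ has only negative exponents, so $v_{p/2}(\psi A-1)\geq0.4m-\lambda$. In particular $v_{p/2}(U)\geq m/4-2\lambda$.

Together with \eqref{Zbounds}, these estimates show that every term of \eqref{Fzeta} has valuation at least $m/3$. Now apply them with $X=Z(\zeta)-Z(\zeta')$. They show that the values of each term at $\zeta$ and at $\zeta'$ differ by an element of valuation at least $v_{p/2}(\zeta-\zeta')+m/4-2\lambda$. So $\zeta\mapsto\zeta-F(\zeta)$ is a contraction of $\mathcal B$, and $F$ has a zero $\zeta$.

\medskip\noindent\textbf{Step 3.} Change the basis of $D$ according to this $\zeta$, so that $M=(1+\Sigma)u^\sigma$. The frame $P=(1+Z)M$ on $[1/2,p/2]$ satisfies
$$P=G_0u^\sigma=G_\infty u^{\sigma'}N\Phi^{-1}.$$
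Its exponents are bounded below by the first expression and above by the second. So $P$ is a finite sum.

Put $B=\partial P\cdot P^{-1}$. By Step 1 and \S\ref{frames} (c), the only poles of $B_n$ in $\mathbb G_m$ are simple poles at roots of $E_n$. The two expressions for $P$ give $B(0)=\sigma$ and $B(\infty)=\sigma'$, as well as $v_0(B-\sigma')>0$. Thus (F1) and (F2) hold. The columns of $P_n$ give (F3), and they identify $D_n$ with the space of solutions. By \S\ref{frames} (c), the Hodge filtration becomes the filtration by order of vanishing.

By Step 2 we have $\ev^0(P)=G_0^\circ$ and $\ev^\infty(P)=G_\infty^\circ N\Phi^{-1}$. The matrices $G_0^\circ$ and $G_\infty^\circ$ are diagonal and congruent to $1$. So the Frobenius of $D$ is $(\ev_n^\infty)^{-1}\circ\tilde N_n\circ\ev_{n+1}^0$, where
$$\tilde N_n=G_{\infty,n}^\circ\,N_n\,(G_{0,n+1}^\circ)^{-1}\equiv N_n .$$
The datum $\cF=(\sigma,\tilde N,B)$ has the required properties.
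\end{proof}

\section{Main result}\label{main}

\begin{lemma}\label{exponents}
Let $\cF$ be a Fuchsian datum with jumps in $[0,h]$. Then $0\leq\sigma_{n,i}\leq deh/(p-1)$. If $\bar\rho(\cF)$ is $m$-generic, then $\cF$ is non-resonant, $G_0^{\pm1}$ is bounded on $(1,\infty)$, and $G_\infty^{\pm1}$ is bounded on $(0,1)$.
\end{lemma}

\begin{proof}
For real $x$, consider the span of the columns of $P_n$ with $\sigma_{n,i}\geq x$. All exponents occurring in it are at least $x$. So $\ev^\infty$ embeds it into the span of the coordinates with $\sigma'_{n,i}\geq x$. Hence, when the entries of $\sigma_n$ and $\sigma_n'$ are sorted, each entry of $\sigma_n'$ is at least the corresponding entry of $\sigma_n$. The sum of the differences is the number of zeros of $\det P_n$ in $\mathbb G_m$, which is at most $deh$. Therefore
$$p\min\sigma_{n+1}\geq\min\sigma_n,\qquad p\max\sigma_{n+1}\leq\max\sigma_n+deh.$$
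The first claim follows by periodicity.

Let $x=\sigma_{n,i}-\sigma_{n,j}$ with $i\neq j$. By genericity $p|x-a|\geq m$ for all integers $a$. This gives \eqref{nonres} for $|a|\leq2deh$, since $C(1+\log_p(2deh))\leq O(\ell)$. For larger $|a|$ we have $p|x-a|\geq p|a|/2\geq C(1+\ord a)$.

Finally, all exponents of $P$ lie in $[0,2deh]$. So $G_0^{(t)}=G_\infty^{(t)}=1$ as soon as $p^t>2deh$. The bounds follow from Lemma \ref{truncate} and Cramer's rule.
\end{proof}

\begin{prop}\label{inj}
Let $\cF$ and $\tilde\cF$ be Fuchsian data with jumps in $[0,h]$ such that $\bar\rho(\cF)\cong\bar\rho(\tilde\cF)$ is $m$-generic. If $D(\cF)\cong D(\tilde\cF)$, then $\cF$ and $\tilde\cF$ are equivalent.
\end{prop}

\begin{proof}
After permuting coordinates we have $\tilde\sigma\equiv\sigma$ modulo $\Z$. Then $\tilde N=\tau N$, where $\tau$ is diagonal with unit entries. We use the type $(\sigma,N)$.

Let $\Upsilon$ be the matrix of the isomorphism. Both $P$ and $\tilde P\Upsilon$ are frames for $D(\cF)$. So $g=\tilde P\Upsilon P^{-1}$ has no poles in $\mathbb G_m$, and it is a finite sum. Put $\xi=u^{\tilde\sigma}\Upsilon u^{-\sigma}\in\cA$. Since $\Upsilon$ commutes with Frobenius, we have
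$$gG_0=\tilde G_0\,\xi,\qquad gG_\infty=\tilde G_\infty\,\tau\varphi(\xi).$$

Put $x=v_{p/2}(\xi-\xi^\circ)$. The series $\tilde G_0\xi^\circ H_0$ has no negative exponents, and its constant term is $\xi^\circ$. So the first equation and Lemma \ref{exponents} show that $g^-$ and $g^\circ-\xi^\circ$ have valuation at least $x-O(\ell)$ at $p/2$. In the same way the second equation shows that $g^+$ and $g^\circ-\tau\varphi(\xi^\circ)$ have valuation at least $x-O(\ell)$ at $1/2$. Therefore
\begin{equation}\label{gbound}
v_s(g-\xi^\circ)\geq x-O(\ell),\qquad v_s(g-\tau\varphi(\xi^\circ))\geq x-O(\ell)\qquad(1/2\leq s\leq p/2).
\end{equation}

In the $(i,j)$ entry of $(g-\xi^\circ)G_0=\tilde G_0\xi-\xi^\circ G_0$, keep only the monomial $u^{\tilde\sigma_i-\sigma_j}$. From $\tilde G_0\xi$ we obtain $\xi$, because $\ev^0(\tilde P)=1$. From $\xi^\circ G_0$ we obtain $\xi^\circ$, because $\ev^0(P)=1$ and $\tilde\sigma_i=\sigma_i$ whenever $\xi^\circ_{ii}\neq0$. So \eqref{gbound} at $s=2$ gives $v_2(\xi-\xi^\circ)\geq x-O(\ell)$. The same argument for $(g-\tau\varphi(\xi^\circ))G_\infty$ at $s=0.9$ gives $v_{0.9p}(\xi-\xi^\circ)\geq x-O(\ell)$.

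By \eqref{gap} we conclude that $x\geq x-O(\ell)+0.4m$. Hence $x=\infty$. Now \eqref{gbound} shows that $g=\xi^\circ=\tau\varphi(\xi^\circ)$ is constant and diagonal. Thus $\tilde B_n=g_nB_ng_n^{-1}$ and $\tilde N_n=g_nN_ng_{n+1}^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
The data in question are non-resonant by Lemma \ref{exponents}. Equivalent data have isomorphic filtered $\varphi$-modules, so the map is well defined by Theorem \ref{intro1}. It is surjective by Proposition \ref{surj} and injective by Proposition \ref{inj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro3}]
Combine Theorems \ref{intro1} and \ref{intro2} with Proposition \ref{ranktwo}. The two inertial characters are distinct. Frobenius interchanges them exactly when an odd number of the $N_n$ are antidiagonal, and this gives the criterion for irreducibility.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slopes}]
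Only cases I and III occur, so all the matrices $\Psi_nN_n$ are diagonal. In case III the integer $R-r=\lceil px_{n+1}\rceil$ is a unit, by non-resonance. Choose $\gamma_n$ with $v(\gamma_n)=t_n$. Then the second diagonal entry of $\Psi_nN_n$ has valuation $r_n-v(\Lambda_n)+\frac12(1-\varepsilon_n)t_n$. The Hodge line is spanned by $e_1+w_ne_2$, with $v(w_n)=z_n+t_n$.

In the bases $w_n^{-1/2}e_1$, $w_n^{1/2}e_2$, the Hodge line is spanned by the sum of the basis vectors. The diagonal entries of Frobenius now have valuations $h_n-v(\lambda_n)$ and $v(\lambda_n)$. We can choose the unit entries of $N_n$ so that they equal $p^{h_n}/\lambda_n$ and $\lambda_n$.
\end{proof}

We finish with $K=\Q_p$. Let $\omega$ be the mod $p$ cyclotomic character, and let $\ind(\omega_2^w)$ be the irreducible representation with determinant $\omega^w$ and inertial characters $\omega_2^w$, $\omega_2^{pw}$. Let $\mu_t$ be the unramified character sending geometric Frobenius to $\bar t$.

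\begin{cor}\label{Qp}
Put $h=k-1$.
\begin{enumerate}
\item Let $n\geq0$ be an integer such that $w=h-n(p-1)\geq0$ and $(h+2n)/(p+1)$ is non-resonant. Put $r=\lfloor w/(p+1)\rfloor$ and $\nu_0=r+v\binom{r+n}r-v\binom{h+n}r$. If
$$\nu_0<v(a_p)<\nu_0+1+v(n(h+n)),$$
then $\bar V_{k,a_p}\cong\ind(\omega_2^w)$. For $n=0$ the upper bound is omitted.
\item Let $j\geq1$ be an integer such that $x=(h-2j)/(p-1)$ is non-resonant and $x>j$. Put $a=\lfloor x\rfloor$. If $t=a_pp^{-j}\binom{a+h-j}j\binom aj^{-1}$ is a unit, then $\bar V_{k,a_p}\cong\mu_t\,\omega^{h-j}\oplus\mu_{1/t}\,\omega^j$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Take the pattern with $\varepsilon=-1$, $i=-n$ and $x=(h+2n)/(p+1)$, and take $N=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. As $\gamma$ varies, $v(\alpha)$ runs through the stated interval. If $n=0$, then Frobenius has trace $\alpha$ and determinant $p^h$, and we are done.

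If $n>0$, the eigenvalues of Frobenius are $\alpha$ and $p^h/\alpha$. We have
$$\nu_0\leq r+\log_p\lfloor x\rfloor<r+(p-1)x/2\leq h/2.$$
The interval cannot contain $h/2$, because $\alpha^2=p^h$ would give a weakly admissible module with scalar Frobenius. So the interval lies below $h/2$, and $\alpha+p^h/\alpha$ runs through all $a_p$ with valuation in it.

(2) Take the pattern with $\varepsilon=1$ and $i=h-j$, and take $N=\diag(1/t',t')$ for a unit $t'$. One eigenvalue of Frobenius is $p^jt'/\Lambda$. Its valuation is less than $h/2$, as above. So the given $a_p$ is the trace for some $t'$ congruent to $t$.
\end{proof}

\begin{rk}\label{compare}
Write $k=b+c(p-1)+2$ with $2\leq b\leq p$, and take $n=c-\nu$ in (1), where $2\nu+1<b$. Then $r=\nu$ and $\nu_0=\nu+v\binom c\nu$, and the reduction is $\ind(\omega_2^{b+1+\nu(p-1)})$. For $c<p$ this is the reduction found in \cite[Theorem 1.1]{GK}, now without the hypothesis $b\geq c+\nu-1$ in the non-resonant range. For general $c$, the term $v\binom c\nu$ is non-zero exactly on the congruence classes excluded in \cite[Theorem 1.1 (i)]{BGV}. Taking $j=1$ in (2) gives the generic formula for slope $1$ in \cite{BGR}.
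\end{rk}

\begin{rk}\label{zigzag}
If $V_{k,a_p}$ comes from a non-resonant datum, then by Corollary \ref{Qp} all $a_p$ of the same valuation give the same reduction on inertia. Ghate's zig-zag theorem \cite{Gh} produces several generic inertial types at a single slope, in certain very large weights. So non-resonant data do not account for all crystalline lifts of a generic $\bar\rho$ once the weights are unbounded.
\end{rk}

\begin{thebibliography}{99}
\bibitem{BLL} R. Bartlett, B. V. Le Hung and B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A. Dotto, arXiv:2604.17466.
\bibitem{BL} J. Bergdall and B. Levin, \emph{Reductions of some two-dimensional crystalline representations via Kisin modules}, Int. Math. Res. Not. (2022).
\bibitem{Be} L. Berger, \emph{Local constancy for the reduction mod $p$ of 2-dimensional crystalline representations}, Bull. Lond. Math. Soc. 44 (2012).
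\bibitem{BLZ} L. Berger, H. Li and H. J. Zhu, \emph{Construction of some families of 2-dimensional crystalline representations}, Math. Ann. 329 (2004).
\bibitem{BGK} B. Bhatt, T. Gee and M. Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.
\bibitem{BGR} S. Bhattacharya, E. Ghate and S. Rozensztajn, \emph{Reductions of Galois representations of slope 1}, J. Algebra 508 (2018).
\bibitem{BGV} S. Bhattacharya, E. Ghate and R. Vangala, \emph{Reductions of crystalline representations of fractional slope $<p-1$}, arXiv:2607.00930.
\bibitem{Br} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Q_p)$, II}, J. Inst. Math. Jussieu 2 (2003).
\bibitem{BuG} K. Buzzard and T. Gee, \emph{Explicit reduction modulo $p$ of certain two-dimensional crystalline representations}, Int. Math. Res. Not. (2009).
\bibitem{CC} F. Cherbonnier and P. Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).
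\bibitem{CD} G. Christol and B. Dwork, \emph{Effective $p$-adic bounds at regular singular points}, Duke Math. J. 62 (1991).
\bibitem{Do} G. Dousmanis, \emph{On reductions of families of crystalline Galois representations}, arXiv:0805.1634.
\bibitem{DGS} B. Dwork, G. Gerotto and F. Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Studies 133, Princeton, 1994.
\bibitem{DR} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).
\bibitem{FL} J.-M. Fontaine and G. Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ec. Norm. Sup. 15 (1982).
\bibitem{GK} A. Ganguli and S. Kumar, \emph{Determination of certain mod $p$ Galois representations using local constancy}, arXiv preprint, June 2024.
\bibitem{Gh} E. Ghate, \emph{Zig-zag for Galois representations}, arXiv preprint, 2022.
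\bibitem{GM} E. Ghate and S. Majumder, \emph{Reductions of Galois representations of slope 2}, arXiv:2610.19293.
\bibitem{Gu} A. Guzman, \emph{Reductions of crystalline representations for small weights}, arXiv:2410.01563.
\bibitem{Ke} K. Kedlaya, \emph{Slope filtrations revisited}, Doc. Math. 10 (2005).
\bibitem{Ki} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006.
\bibitem{LLHLM} D. Le, B. V. Le Hung, B. Levin and S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).
\bibitem{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.
\bibitem{Liu} T. Liu, \emph{A note on lattices in semi-stable representations}, Math. Ann. 346 (2010).
\bibitem{Ro} S. Rozensztajn, \emph{An algorithm for computing the reduction of 2-dimensional crystalline representations of $\mathrm{Gal}(\Qbar/\Q_p)$}, arXiv:1603.00763.
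\end{thebibliography}

\end{document}
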